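\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}{\mathbb}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\frA}{\mathfrak{A}}
\newcommand{\rest}{\mathbin{\restriction}}

\title{Saturated ideals on $[\lambda]^\omega$ from one Woodin cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda$ be a regular uncountable cardinal. From a single Woodin cardinal
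above $\lambda$, we force a restriction of the nonstationary ideal on
$[\lambda]^\omega$ to be $\lambda^+$-saturated. We deduce that the L\'evy
collapse of a Woodin cardinal to $\lambda^+$ adds a normal, fine,
$\lambda^+$-saturated ideal on $[\lambda]^\omega$, and we show that the large
cardinal hypothesis is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Saturated ideals allow small cardinals to be critical points of generic
elementary embeddings with highly closed targets, and measuring their
consistency strength is a basic problem in the theory of large cardinals. For
ideals on $\omega_1$ this problem has been solved. For ideals on larger sets, the
upper bounds have tended to remain near huge cardinals, far from the lower bounds
that inner model theory provides. In this article we close this gap for ideals on
the countable subsets of a regular cardinal. We first fix terminology and review
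what was known.

\begin{definition}
  Suppose that $\lambda$ is an uncountable cardinal. We write $[X]^\omega$ for the
  set of countably infinite subsets of $X$. All ideals are proper and countably
  complete.
  \begin{enumerate}
    \item An ideal $I$ on $[\lambda]^\omega$ is \emph{saturated} if it is normal
    and fine and $\calP([\lambda]^\omega)/I$ has the $\lambda^+$-cc.
    \item $\NS_{\omega_1,\lambda}$ is the nonstationary ideal on
    $[\lambda]^\omega$. It is \emph{locally saturated} if
    $\NS_{\omega_1,\lambda}\rest S$ is saturated for some stationary
    $S\subseteq[\lambda]^\omega$.
    \item A normal ideal $J$ on $\omega_1$ is \emph{presaturated} if it is
    precipitous and forcing with $\calP(\omega_1)/J$ preserves $\omega_2$.
  \end{enumerate}
\end{definition}

For $\lambda=\omega_1$, clause (1) is the usual notion of a normal
$\omega_2$-saturated ideal on $\omega_1$. Kunen \cite{Kunen} obtained such an
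ideal from a huge cardinal. Foreman, Magidor and Shelah \cite{FMS} replaced the
huge cardinal by a supercompact one, and Shelah brought the hypothesis down to
what turned out to be the exact level.

\begin{theorem}[{Shelah, see \cite[Ch.~XVI]{Shelah}}]\label{thm:Shelah}
  If there is a Woodin cardinal, then the nonstationary ideal on $\omega_1$ is
  saturated in some forcing extension.
\end{theorem}

\begin{theorem}[{\cite[\S 7]{Steel}, \cite{JensenSteel}; see also \cite{CS}}]
\label{thm:JensenSteel}
  If the existence of a presaturated ideal on $\omega_1$ is consistent with
  $\mathsf{ZFC}$, then so is the existence of a Woodin cardinal.
\end{theorem}

For $\lambda\geq\omega_2$, the full ideal $\NS_{\omega_1,\lambda}$ is never
saturated; the last cases of this were proved by Foreman and Magidor \cite{FM}.
Local saturation is therefore the most that an analogue of Theorem
\ref{thm:Shelah} can assert. Saturated ideals on sets such as $[\omega_2]^\omega$
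are consistent, but the constructions known to us descend from Kunen's and start
from at least an almost huge cardinal; see \cite{ForemanHandbook} and
\cite{Eskew}. From a Woodin cardinal, Goldring obtained the weaker property of
presaturation.

\begin{theorem}[\cite{Goldring}]\label{thm:Goldring}
  Suppose that $\lambda$ is a regular uncountable cardinal and $\delta>\lambda$ is
  Woodin. Then $\NS_{\omega_1,\lambda}$ is presaturated after forcing with
  $\Col(\lambda,{<}\delta)$.
\end{theorem}

This leaves the question whether saturation on $[\lambda]^\omega$, for
$\lambda\geq\omega_2$, needs more than a Woodin cardinal. We show that it does
not, for any regular $\lambda$, even if the ideal is required to be a restriction
of the nonstationary ideal.

The proof uses the method of sealing antichains from \cite{FMS}, and the Woodin
cardinal enters as in Shelah's proof of Theorem \ref{thm:Shelah}, for which we
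follow the outline in \cite{Schindler}. What has to be supplied is an iteration
theorem. To preserve $\lambda$ we use supports of size less than $\lambda$, but
stationarity in $[\lambda]^\omega$ is tested by countable models, and such a model
does not contain all the coordinates mentioned by its conditions. We deal with this
by working below a generic stationary set on which the supremum function is
injective, and by choosing the iterands so that a sequence of conditions generic
over a model switches off the requirements at all coordinates outside that model.

In Section \ref{sec:Catching}, we describe the sets through which clubs will be
shot. Section \ref{sec:Iteration} contains the iteration theorem. In Section
\ref{sec:Saturation}, we prove our main result, Theorem \ref{thm:main}, which makes
$\NS_{\omega_1,\lambda}$ locally saturated from one Woodin cardinal. We then show
that the model of Theorem \ref{thm:Goldring} already contains a saturated ideal on
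$[\lambda]^\omega$, and that a proper class of Woodin cardinals yields a model in
which $\NS_{\omega_1,\lambda}$ is locally saturated exactly when $\lambda$ is
regular. In Section \ref{sec:Strength}, we obtain an equiconsistency by a reduction
to Theorem \ref{thm:JensenSteel}. Section \ref{sec:Questions} records some
remaining problems.

\section{Catching antichains}
\label{sec:Catching}

Throughout Sections \ref{sec:Catching} and \ref{sec:Iteration}, $\lambda$ is a
regular uncountable cardinal. Recall that, for uncountable $X$, a set
$B\subseteq[X]^\omega$ is stationary if and only if, for each
$F:X^{<\omega}\rightarrow X$, some member of $B$ is closed under $F$. We denote
pointwise images by $f[x]$, and we write
\[
  y\sqsubseteq y' \quad\text{if}\quad y\subseteq y' \text{ and }
  y\cap\lambda=y'\cap\lambda.
\]
The next definition adapts the spanning sets of \cite{FJZ}, with $\lambda$ in
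place of $\omega_1$.

\begin{definition}\label{def:spanning}
  Suppose that $S\subseteq[\lambda]^\omega$ and $\mu\geq\lambda$ is an ordinal. A
  set $Y\subseteq[\mu]^\omega$ is \emph{$S$-spanning} if the following holds for
  every regular $\theta>2^{|\mu|}$ and every expansion $\frA$ of $(H_\theta,\in)$
  in a countable language. Whenever $N\prec\frA$ is countable,
  $\lambda,S,\mu,Y\in N$ and $N\cap\lambda\in S$, there is a countable
  $N'\prec\frA$ such that $N\sqsubseteq N'$ and $N'\cap\mu\in Y$.
\end{definition}

The set $[\mu]^\omega$ is trivially $S$-spanning. The example that we need is
obtained as follows.

\begin{definition}\label{def:catching}
  Suppose that $2^\lambda=\lambda^+$ and that $S\subseteq[\lambda]^\omega$ has size
  at most $\lambda$. Let $H=H_{\lambda^{++}}$, and let $\calA\subseteq\calP(S)$.
  Note that $\calA$, and every function from $\calA$ to $\lambda$, belongs to $H$.
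  \begin{enumerate}
    \item A set $y$ \emph{catches} $\calA$ if $y\cap\lambda\in A$ for some
    $A\in\calA\cap y$.
    \item $B(\calA)$ is the set of all countable $y\prec H$ such that $\calA\in y$,
    $y\cap\lambda\in S$, and no countable $y'\prec H$ with $y\sqsubseteq y'$
    catches $\calA$.
    \item $\calA$ is \emph{semiproper} if $B(\calA)$ is nonstationary in
    $[H]^\omega$.
    \item If $\mu=|H|$ and $b:\mu\rightarrow H$ is a bijection, then $Y(S,b)$ is
    the set of $z\in[\mu]^\omega$ such that $b[z]$ catches every semiproper family
    that belongs to $b[z]$.
  \end{enumerate}
\end{definition}

\begin{lemma}\label{lem:spanning}
  In the situation of Definition \ref{def:catching}, $Y(S,b)$ is $S$-spanning.
\end{lemma}

\begin{proof}
  Let $\theta$, $\frA$ and $N$ be as in Definition \ref{def:spanning}, for
  $Y=Y(S,b)$. The set $H$ and the map $\calA\mapsto B(\calA)$ are definable in
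  $H_\theta$ from $\lambda$ and $S$. By elementarity, $N$ contains a bijection $b'$
  with $Y=Y(S,b')$, so we may assume that $b\in N$.

  Suppose that $\calA\in N$ is semiproper. Then $N$ contains a function witnessing
  that $B(\calA)$ is nonstationary, so $N\cap H\notin B(\calA)$. Hence there are a
  countable $y'\prec H$ with $N\cap H\sqsubseteq y'$ and an $A\in\calA\cap y'$ with
  $N\cap\lambda\in A$. Let
  \[
    N_1=\{g(A)\mid g\in N \text{ is a function with domain }\calA\}.
  \]
  Since $H_\theta$ contains all functions from $\calA$ to $H_\theta$, the
  Tarski--Vaught test gives $N_1\prec\frA$. Clearly $N\cup\{A\}\subseteq N_1$. Every
  element of $N_1\cap\lambda$ has the form $g(A)$ for some
  $g:\calA\rightarrow\lambda$ in $N$. Such a $g$ lies in $N\cap H\subseteq y'$, so
  $g(A)\in y'\cap\lambda=N\cap\lambda$. Thus $N\sqsubseteq N_1$, and $N_1$ catches
  $\calA$.

  Catching $\calA$ is preserved under $\sqsubseteq$-extensions. Repeating this step
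  $\omega$ times, with bookkeeping, and taking the union, we obtain a countable
  $N'\prec\frA$ such that $N\sqsubseteq N'$ and $N'$ catches every semiproper
  family in $N'$. As $b[N'\cap\mu]=N'\cap H$, we have $N'\cap\mu\in Y$.
\end{proof}

\section{The iteration}
\label{sec:Iteration}

Fix an inaccessible cardinal $\delta>\lambda$. We will add a stationary set
$S\subseteq[\lambda]^\omega$ and then shoot clubs through $S$-spanning sets,
imposing no requirement outside $S$. As with Shelah's $S$-complete forcing
\cite[Ch.~V]{Shelah}, it is the complement of $S$ that provides closure. Sets on
which the supremum function is injective, as it will be on $S$, are called
\emph{skinniest} in \cite{MU}.

\subsection{The forcing and its basic properties}

Let $\bb{S}$ consist of all sequences $s$ of length less than $\lambda$ such that,
for each $\nu\in\dom(s)$, either $s(\nu)=\emptyset$, or $\nu$ is a limit ordinal and
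$s(\nu)$ is a countable cofinal subset of $\nu$. We order $\bb{S}$ by extension and
let $\dot S$ name the set $S$ of nonempty values of the generic sequence. No member
of $S$ has a largest element, and distinct members have distinct suprema.

\begin{definition}
  Given $S$, an ordinal $\mu\geq\lambda$ and $Y\subseteq[\mu]^\omega$, let
  $\bb{Q}(Y)$ be the set of all $f\in{}^{<\lambda}\mu$ such that, for every $x\in S$
  with $x\subseteq\dom(f)$,
  \[
    f[x]\cap\lambda=x \quad\Longrightarrow\quad f[x]\in Y.
  \]
  We call this implication the \emph{requirement at $x$}. The order is extension.
\end{definition}

Suppose that $f\in\bb{Q}(Y)$ and $\dom(f)\leq\xi<\lambda$. Extend $f$ to $f'$ of
length $\xi+1$ by giving it the constant value $\xi$ on $[\dom(f),\xi)$ and an
arbitrary value below $\mu$ at $\xi$. If $x\in S$ is contained in $\xi+1$ but not in
$\dom(f)$, then $x\subseteq\xi$ and $\xi\in f'[x]\setminus x$. So $f'\in\bb{Q}(Y)$,
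whatever $S$ and $Y$ may be. We refer to this operation as \emph{padding}.

\begin{definition}\label{def:iteration}
  A \emph{spanning iteration} is a sequence
  $\vec Y=\langle\mu_\sigma,\dot Y_\sigma\mid 0<\sigma<\delta\rangle$, with
  associated posets $\bb{P}_\alpha$ for $0<\alpha\leq\delta$, satisfying the
  following.
  \begin{enumerate}
    \item $\mu_\sigma$ is an ordinal in $[\lambda,\delta)$, and
    $\dot Y_\sigma\in V_\delta$ is a $\bb{P}_\sigma$-name for an $\dot S$-spanning
    subset of $[\mu_\sigma]^\omega$.
    \item Conditions in $\bb{P}_\alpha$ are functions $p$ such that
    \begin{itemize}
      \item $0\in\dom(p)\subseteq\alpha$, $|\dom(p)|<\lambda$ and $p(0)\in\bb{S}$;
      \item for nonzero $\sigma\in\dom(p)$, we have
      $p(\sigma)\in{}^{<\lambda}\mu_\sigma$, and $p\rest\sigma$ forces in
      $\bb{P}_\sigma$ that $p(\sigma)\in\bb{Q}(\dot Y_\sigma)$.
    \end{itemize}
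    \item $q\leq p$ if $\dom(p)\subseteq\dom(q)$ and $p(\sigma)\subseteq q(\sigma)$
    for all $\sigma\in\dom(p)$.
  \end{enumerate}
  We identify $\bb{P}_1$ with $\bb{S}$ and write $\bb{P}$ for $\bb{P}_\delta$. A
  condition is \emph{flat} if all its values have the same length, and this length
  is a successor ordinal.
\end{definition}

Fix a spanning iteration for the rest of this section. If $G$ is
$\bb{P}$-generic, we write $G_\alpha$ for $G\cap\bb{P}_\alpha$.

\begin{lemma}\label{lem:basic}
  Suppose that $0<\beta\leq\alpha\leq\delta$.
  \begin{enumerate}
    \item If $p\in\bb{P}_\alpha$, $q\in\bb{P}_\beta$ and $q\leq p\rest\beta$, then
    $q\cup(p\rest[\beta,\alpha))\in\bb{P}_\alpha$. Hence $\bb{P}_\beta$ is a
    complete suborder of $\bb{P}_\alpha$, and restriction is a projection.
    \item The flat conditions form a dense, $\lambda$-directed closed subset of
    $\bb{P}_\alpha$.
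    \item If $\alpha>\lambda$ is inaccessible and $\mu_\sigma<\alpha$ whenever
    $0<\sigma<\alpha$, then $\bb{P}_\alpha=\bb{P}\cap V_\alpha$, and
    $\bb{P}_\alpha$ has the $\alpha$-cc.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Clause (1) follows by induction along the coordinates, since strengthening
  $p\rest\sigma$ preserves what it forces.

  In (2), density follows by padding, where $p(0)$ is lengthened with the value
  $\emptyset$. Let $D$ be a nonempty directed set of fewer than $\lambda$ flat
  conditions, let $\nu$ be the supremum of their lengths, and let $p$ be their
  coordinatewise union. By directedness, each value of $p$ has length $\nu$. If
  $\nu$ is a limit ordinal, append $\emptyset$ to $p(0)$ and $0$ to all other values.
  We check by induction on $\sigma$ that $p\rest\sigma$ is a condition. If it is,
  and $\sigma\in\dom(p)$, then it forces that $r(\sigma)\in\bb{Q}(\dot Y_\sigma)$
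  for all $r\in D$ with $\sigma\in\dom(r)$. It also forces that no member of
  $\dot S$ has supremum $\nu$. So every requirement on $p(\sigma)$ is a requirement
  on some such $r(\sigma)$, and is met. Thus $p$ is a flat lower bound for $D$.

  The first assertion of (3) is clear. Among any $\alpha$ flat conditions, the
  $\Delta$-system lemma yields two that agree on their common coordinates. Their
  union is a condition, by the same induction as in (1).
\end{proof}

In particular, $\bb{P}$ adds no sequences of ground model sets of length less than
$\lambda$. If $G$ is $\bb{P}$-generic and $0<\sigma<\delta$, then, by padding,
\[
  F_\sigma=\bigcup\{p(\sigma)\mid p\in G,\ \sigma\in\dom(p)\}
\]
maps $\lambda$ onto $\mu_\sigma$. It satisfies the requirement at every $x\in S$.

\subsection{Generic conditions}

Let $\theta>\delta$ be a regular cardinal. Given a $\bb{P}_\alpha$-generic filter
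$G_\alpha$, let $\frA_\alpha$ denote the structure
$(H_\theta^{V[G_\alpha]},\in,H_\theta^V)$.

\begin{definition}
  Let $0<\alpha\leq\delta$. A pair $(N,q)$ is \emph{$\alpha$-good} if
  \begin{enumerate}
    \item $N\prec H_\theta$ is countable, $\lambda,\vec Y,\alpha\in N$, and
    $q\in\bb{P}_\alpha$;
    \item for every dense open $D\subseteq\bb{P}_\alpha$ in $N$, $q$ extends a
    member of $D\cap N$;
    \item $q(0)(\sup(N\cap\lambda))=N\cap\lambda$.
  \end{enumerate}
\end{definition}

A pair remains good if $q$ is strengthened. If $(N,q)$ is $\alpha$-good and
$q\in G_\alpha$, then $N[G_\alpha]\prec\frA_\alpha$ and
$N[G_\alpha]\cap\lambda=N\cap\lambda\in S$. We also have a converse.

\begin{lemma}\label{lem:descend}
  Suppose that, in $V[G_\alpha]$, $N^*\prec\frA_\alpha$ is countable,
  $\lambda,\vec Y,\alpha,G_\alpha\in N^*$, and $N^*\cap\lambda\in S$. Let
  $N=N^*\cap V$. Then $N\in V$, $N^*=N[G_\alpha]$, and there is $q\in G_\alpha$
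  below every member of $G_\alpha\cap N$ such that $(N,q)$ is $\alpha$-good.
\end{lemma}

\begin{proof}
  Both $N$ and $G_\alpha\cap N$ are in $V$ by Lemma \ref{lem:basic}(2). By
  elementarity, $N\prec H_\theta^V$, every element of $N^*$ has a name in $N$, and
  $G_\alpha\cap N$ meets every dense subset of $\bb{P}_\alpha$ that lies in $N$. By
  Lemma \ref{lem:basic}(2) again, densely many conditions either extend all members
  of $G_\alpha\cap N$ or are incompatible with one of them. So $G_\alpha\cap N$ has
  a lower bound $q\in G_\alpha$, and we may take $q(0)$ to be defined at
  $\sup(N\cap\lambda)$.
\end{proof}

We can now prove the iteration theorem. The model is allowed to grow, but its
intersection with $\lambda$ is not.

\begin{theorem}\label{thm:iteration}
  Suppose that $0<\beta\leq\alpha\leq\delta$, $(N,q)$ is $\beta$-good,
  $\alpha\in N$, $p\in\bb{P}_\alpha\cap N$, and $q\leq p\rest\beta$. Then there is
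  an $\alpha$-good pair $(N',q')$ such that $N\sqsubseteq N'$ and $q'\leq q,p$.
\end{theorem}

\begin{proof}
  We argue by induction on $\alpha$, and may assume that $\beta<\alpha$. Let
  $x=N\cap\lambda$ and $\nu=\sup(x)$.

  Suppose first that $\alpha=\sigma+1$. By the inductive hypothesis, we may assume
  that $\beta=\sigma$. We may also assume that $\sigma\in\dom(p)$. Let $G_\sigma$ be
  generic with $q\in G_\sigma$, and work in $V[G_\sigma]$. As $Y_\sigma$ is
  $S$-spanning, there is a countable $N^*\prec\frA_\sigma$ with
  $N[G_\sigma]\sqsubseteq N^*$ and $N^*\cap\mu_\sigma\in Y_\sigma$. Choose a
  descending sequence $\langle f_n\mid n<\omega\rangle$ in
  $\bb{Q}(Y_\sigma)\cap N^*$ that starts with $p(\sigma)$ and meets every dense
  subset of $\bb{Q}(Y_\sigma)$ in $N^*$, and let $f=\bigcup_n f_n$. By padding and
  elementarity, $\dom(f)=\nu$ and $f[x]=N^*\cap\mu_\sigma\in Y_\sigma$. Every other
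  member of $S$ that is contained in $\nu$ is contained in some $\dom(f_n)$. So
  $f\in\bb{Q}(Y_\sigma)$.

  Let $N'=N^*\cap V$. By Lemma \ref{lem:descend}, choose $w\in G_\sigma$ below $q$
  and below all of $G_\sigma\cap N'$, strong enough to force that
  $f\in\bb{Q}(\dot Y_\sigma)$. Let $q'=w\cup\{(\sigma,f)\}$. If $D\in N'$ is dense
  open in $\bb{P}_\alpha$, then
  \[
    \{r(\sigma)\mid r\in D,\ \sigma\in\dom(r),\ r\rest\sigma\in G_\sigma\}
  \]
  is dense in $\bb{Q}(Y_\sigma)$ and belongs to $N^*$. It therefore contains some
  $f_n$, with a witness $r\in N'$, and then $q'\leq r$. The pair $(N',q')$ is in $V$
  and is as required.

  Suppose now that $\alpha$ is a limit ordinal. We construct increasing ordinals
  $\alpha_n<\alpha$, $\alpha_n$-good pairs $(N_n,q_n)$, and conditions
  $p_n\in\bb{P}_\alpha\cap N_n$, for $n<\omega$, such that
  \begin{itemize}
    \item $\alpha_0=\beta$, $N_0=N$, $q_0\leq q$ and $p_0=p$;
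    \item $q_n$ is flat and $q_n\leq p_n\rest\alpha_n$;
    \item $N_n\sqsubseteq N_{n+1}$, $q_{n+1}\leq q_n$ and $p_{n+1}\leq p_n$.
  \end{itemize}
  At step $n$, we are handed a dense open $D\subseteq\bb{P}_\alpha$ in $N_n$ and an
  ordinal $\eta\in N_n\cap\alpha$. Consider the set of $w\in\bb{P}_{\alpha_n}$ that
  are either incompatible with $p_n\rest\alpha_n$ or extend $r\rest\alpha_n$ for
  some $r\in D$ with $r\leq p_n$. This set is dense open by Lemma
  \ref{lem:basic}(1), and it lies in $N_n$. Since $(N_n,q_n)$ is good, there is
  thus $p_{n+1}\in D\cap N_n$ with $p_{n+1}\leq p_n$ and
  $q_n\leq p_{n+1}\rest\alpha_n$. Pick $\alpha_{n+1}\in N_n\cap\alpha$ above
  $\alpha_n$ and $\eta$. Applying the inductive hypothesis to $(N_n,q_n)$ and
  $p_{n+1}\rest\alpha_{n+1}$, and then padding, gives $(N_{n+1},q_{n+1})$.

  Let $N'=\bigcup_n N_n$ and $\alpha^*=\sup_n\alpha_n$. Then $N'\cap\lambda=x$. By
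  bookkeeping, we arrange that $N'\cap\alpha\subseteq\alpha^*$ and that every dense
  open subset of $\bb{P}_\alpha$ in $N'$ contains some $p_n$. Let
  $q^*\in\bb{P}_{\alpha^*}$ be a lower bound for the $q_n$, and note that
  $q^*\leq p_n\rest\alpha^*$ for all $n$. It remains to deal with the coordinates in
  \[
    d=\bigcup_{n<\omega}\dom(p_n)\setminus\alpha^*.
  \]
  None of these belongs to $N'$. For $\sigma\in d$, let $f_\sigma$ be the union of
  the sequences $p_n(\sigma)$.

  \begin{claim}\label{claim:off}
    For every $\sigma\in d$, we have $\dom(f_\sigma)=\nu$ and
    $f_\sigma[x]\cap\lambda\neq x$.
  \end{claim}

  \begin{proof}
    For each $n$, the supremum of the lengths of the values of $p_n$ lies in
    $N'\cap\lambda$. Hence $\dom(f_\sigma)\leq\nu$.

    Fix $n$ with $\sigma\in\dom(p_n)$, and fix an injection
    $e:\dom(p_n)\setminus\{0\}\rightarrow\lambda$ in $N'$. As $\sigma\notin N'$, we
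    have $e(\sigma)\notin x$. Given $\zeta\in x$, let $D$ be the set of
    $r\in\bb{P}_\alpha$ with $\dom(p_n)\subseteq\dom(r)$ for which there is
    $\xi\in(\zeta,\lambda)$ such that
    \[
      r(\tau)(\xi)=e(\tau)\quad\text{for all }\tau\in\dom(e).
    \]
    By padding, $D$ is dense open, and $D\in N'$. So some $p_m$ is in $D$, and by
    elementarity this is witnessed by some $\xi\in x$. It follows that
    $\dom(f_\sigma)>\zeta$ and that
    $e(\sigma)=f_\sigma(\xi)\in(f_\sigma[x]\cap\lambda)\setminus x$.
  \end{proof}

  Let $q'=q^*\cup\{(\sigma,f_\sigma)\mid\sigma\in d\}$. We verify by induction along
  $d$ that $q'$ is a condition. Suppose that $\sigma\in d$ and $q'\rest\sigma$ is a
  condition. It extends every $p_n\rest\sigma$, so it forces that $f_\sigma$ meets
  the requirement at every member of $\dot S$ with supremum below $\nu$. It also
  forces that $x$ is the only member of $\dot S$ with supremum $\nu$, and the
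  requirement at $x$ holds vacuously by Claim \ref{claim:off}. So
  $q'\in\bb{P}_\alpha$. Since $q'$ extends $q$ and every $p_n$, the pair $(N',q')$
  is $\alpha$-good.
\end{proof}

\begin{corollary}\label{cor:preservation}
  Let $G$ be $\bb{P}$-generic and $0<\beta<\delta$. Suppose that, in $V[G_\beta]$,
  $X\supseteq\lambda$ is a transitive set of size less than $\delta$ and
  $B\subseteq[X]^\omega$ is a stationary set such that, for all $y\in B$,
  \begin{enumerate}
    \item $y\cap\lambda\in S$;
    \item every countable $y'\prec(X,\in)$ with $y\sqsubseteq y'$ is in $B$.
  \end{enumerate}
  Then $B$ is stationary in $V[G]$. Moreover, $S$ is stationary in $V[G]$.
\end{corollary}

\begin{proof}
  Suppose that $B$ is not stationary in $V[G]$. Fix $\bb{P}_\beta$-names $\dot X$
  and $\dot B$, a $\bb{P}$-name $\dot F$, and $p\in G$ such that $p\rest\beta$
  forces the hypotheses and $p$ forces that no member of $\dot B$ is closed under
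  $\dot F:\dot X^{<\omega}\rightarrow\dot X$. In $V[G_\beta]$, choose a countable
  $N^*\prec\frA_\beta$ that contains these objects and
  $\lambda,\vec Y,\beta,G_\beta$, with $N^*\cap X\in B$. Lemma \ref{lem:descend}
  gives a $\beta$-good pair $(N,q)$ such that $p,\dot F,\dot X\in N$,
  $q\leq p\rest\beta$, and $q$ forces that $N[\dot G_\beta]\cap\dot X\in\dot B$.
  Let $(N',q')$ be a $\delta$-good pair given by Theorem \ref{thm:iteration}.

  Now interpret all names by a generic filter $G'$ containing $q'$, and let
  $y'=N'[G']\cap X$. Then $y'\prec(X,\in)$, $y'$ is closed under $F$, and
  $N[G'_\beta]\cap X\sqsubseteq y'$. Being countable, $y'$ lies in $V[G'_\beta]$.
  So $y'\in B$ by (2), which is impossible as $p\in G'$.

  For the last assertion, it suffices to show that $S$ is stationary in $V[G_1]$,
  since we can then take $X=\lambda$ and $B=S$. Let $s\in\bb{S}$, let $\dot F$ name
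  a function from $\lambda^{<\omega}$ to $\lambda$, and let $N\prec H_\theta$ be
  countable with $\lambda,s,\dot F\in N$. The union of an $N$-generic descending
  sequence in $\bb{S}\cap N$ below $s$ has length $\sup(N\cap\lambda)$. Appending
  the value $N\cap\lambda$ gives a condition forcing that $N\cap\lambda$ is in
  $\dot S$ and is closed under $\dot F$.
\end{proof}

\section{Saturation}
\label{sec:Saturation}

We use Woodin cardinals through the following standard characterization. The
closure of $M$ is obtained by using extenders of inaccessible length.

\begin{fact}[{see \cite[Thm.~26.14]{Kanamori}}]\label{fact:Woodin}
  Suppose that $\delta$ is Woodin and $Z\subseteq V_\delta$. Then there are
  stationarily many inaccessible $\kappa<\delta$ such that, for every
  $\gamma<\delta$, there is an elementary $j:V\rightarrow M$ with critical point
  $\kappa$ satisfying $j(\kappa)>\gamma$, $V_\gamma\subseteq M$,
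  ${}^\omega M\subseteq M$ and $j(Z)\cap V_\gamma=Z\cap V_\gamma$.
\end{fact}

\begin{theorem}\label{thm:main}
  Suppose that $\lambda$ is a regular uncountable cardinal and $\delta>\lambda$ is
  Woodin. Then there is a $\lambda$-directed closed, $\delta$-cc forcing notion of
  size $\delta$ which forces that
  \begin{enumerate}
    \item $\lambda^{<\lambda}=\lambda$ and $2^\lambda=\lambda^+=\delta$;
    \item there is a stationary $S\subseteq[\lambda]^\omega$, on which the supremum
    function is injective, such that $\NS_{\omega_1,\lambda}\rest S$ is saturated.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We define a spanning iteration by recursion. If $\sigma$ is not an inaccessible
  cardinal above $\lambda$, let $\mu_\sigma$ be the ordinal $\lambda+\sigma$, and let
  $\dot Y_\sigma$ name $[\mu_\sigma]^\omega$. Suppose that
  $\kappa\in(\lambda,\delta)$ is inaccessible. We will have $\mu_\sigma<\kappa$ for
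  all earlier $\sigma$. So $\bb{P}_\kappa$ has size $\kappa$, has the $\kappa$-cc,
  and collapses all cardinals in $(\lambda,\kappa)$. It therefore forces that
  $2^\lambda=\lambda^+=\kappa$ and $|H_{\lambda^{++}}|=(2^\kappa)^V$. Let
  $\mu_\kappa=2^\kappa$, let $\dot b_\kappa$ name a bijection from $\mu_\kappa$ onto
  $H_{\lambda^{++}}$, and let $\dot Y_\kappa$ name $Y(\dot S,\dot b_\kappa)$. This
  is permitted by Lemma \ref{lem:spanning}.

  Our forcing notion is the set of flat conditions in $\bb{P}$. By Lemma
  \ref{lem:basic} it has the stated properties and forces (1), and by Corollary
  \ref{cor:preservation} it forces that $\dot S$ is stationary.

  Let $G$ be $\bb{P}$-generic. Call a family of subsets of $S$ \emph{predense} if
  every stationary subset of $S$ has stationary intersection with one of its
  members. Suppose that $\{A_i\mid i<\delta\}$ is predense in $V[G]$. We will find
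  $\kappa<\delta$ such that $\calA=\{A_i\mid i<\kappa\}$ is predense in $V[G]$.
  Applied to maximal antichains, this shows that $\NS_{\omega_1,\lambda}\rest S$ is
  saturated.

  In $V$, fix a sequence $\langle\dot A_i\mid i<\delta\rangle$ of nice names for the
  $A_i$, each forced to be a subset of $\dot S$. By the chain condition, each
  $\dot A_i$ is in $V_\delta$. Let $C$ be the club of $\gamma\in(\lambda,\delta)$
  such that $\dot A_i\in V_\gamma$ for all $i<\gamma$. If $\gamma\in C$ is
  inaccessible, these are $\bb{P}_\gamma$-names. Let $Z\subseteq V_\delta$ be the
  disjoint union of $\bb{P}$ and the graphs of $\sigma\mapsto\mu_\sigma$ and
  $i\mapsto\dot A_i$, and choose $\kappa\in C$ as in Fact \ref{fact:Woodin}. Let
  $H=H_{\lambda^{++}}^{V[G_\kappa]}$, and let
  \[
    g=b_\kappa\circ F_\kappa,
  \]
  a surjection from $\lambda$ onto $H$ in $V[G_{\kappa+1}]$.

  \begin{claim}\label{claim:semiproper}
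    In $V[G_\kappa]$, the family $\calA$ is semiproper.
  \end{claim}

  \begin{proof}
    Suppose that $B=B(\calA)^{V[G_\kappa]}$ is stationary in $V[G_\kappa]$. By
    Corollary \ref{cor:preservation}, it is stationary in $V[G]$. Club many
    $y\in[H]^\omega$ satisfy $y=g[y\cap\lambda]$, so
    \[
      T=\{x\in S\mid g[x]\in B\}
    \]
    is stationary in $V[G]$. Fix $i<\delta$ such that $T\cap A_i$ is stationary, and
    an inaccessible $\gamma\in C$ above $\kappa$ and $i$. Then $T\cap A_i$ belongs
    to $V[G_\gamma]$ and is stationary there.

    In $V$, let $j:V\rightarrow M$ be given by Fact \ref{fact:Woodin} for $\kappa$
    and $\gamma$. In $M$, $j(\vec Y)$ is a spanning iteration for the same
    $\lambda$, and its stage $j(\kappa)$ is $j(\bb{P}_\kappa)$. By the choice of $Z$
    and Lemma \ref{lem:basic}(3), applied in $M$, its stage $\gamma$ is
    $j(\bb{P})\cap V_\gamma=\bb{P}_\gamma$. Likewise, the $i$th term of
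    $j(\langle\dot A_k\mid k<\kappa\rangle)$ is $\dot A_i$.

    Let $K=j(H_{\delta^+}^V)$, and let $\theta$ be regular and large enough that $K$
    and $j\rest H_{\delta^+}^V$ are in $H_\theta^V$. In $V[G_\gamma]$, choose a
    countable $N^*\prec\frA_\gamma$ that contains these two objects and
    $\lambda,\vec Y,\kappa,\gamma,i,\dot A_i,g,G_\gamma$, such that
    \[
      x=N^*\cap\lambda\in T\cap A_i.
    \]
    Let $N=N^*\cap V$ and $N^-=N\cap H_{\delta^+}^V$. Every element of $H$ has a
    $\bb{P}_\kappa$-name in $H_{\delta^+}^V$, so
    $N^-[G_\kappa]\cap H=N^*\cap H=g[x]\in B$. By Lemma \ref{lem:descend}, there is
    $q\in G_\gamma$ such that $(N,q)$ is $\gamma$-good and, for the canonical
    $\bb{P}_\kappa$-names $\dot H$ and $\dot B$,
    \begin{equation}\label{eq:forced}
      q\Vdash_{\bb{P}_\gamma}
      \text{``}N^-[\dot G_\kappa]\cap\dot H\in\dot B\text{ and }x\in\dot A_i
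      \text{''}.
    \end{equation}

    Let $N_0=N\cap K$. As $M$ is closed under countable sequences, $N_0$ is in $M$
    and is countable there. Moreover, $N_0\prec K=(H_{j(\delta)^+})^M$,
    $N_0\cap\lambda=x$, $j[N^-]\subseteq N_0$ and $N\cap V_\gamma\subseteq N_0$. In
    particular, $N_0$ contains $\lambda$, $j(\vec Y)$, $j(\kappa)$ and $\dot A_i$,
    and it also contains $\gamma$. So, in $M$, the pair $(N_0,q)$ is $\gamma$-good
    for $j(\vec Y)$. Applying Theorem \ref{thm:iteration} in $M$, with the trivial
    condition as $p$, we obtain a $j(\kappa)$-good pair $(N',q')$ with
    $N_0\sqsubseteq N'$ and $q'\leq q$.

    Let $G'$ be $j(\bb{P}_\kappa)$-generic over $V$ with $q'\in G'$. For the rest of
    the proof of the claim, interpret all names by $G'$ rather than $G$. Since $j$
    fixes each condition of $\bb{P}_\kappa$, it lifts to
    $j:V[G'_\kappa]\rightarrow M[G']$, and $j(S)=S$. Let
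    \[
      y=N^-[G'_\kappa]\cap H\qquad\text{and}\qquad y'=N'[G']\cap j(H).
    \]
    By \eqref{eq:forced}, $y\in B$ and $x\in A_i$. In $M[G']$, $y'$ is a countable
    elementary submodel of $j(H)$, and $y'\cap\lambda=x=y\cap\lambda$ by goodness.
    As $y$ is countable and $j[N^-]\subseteq N'$, we have $j(y)=j[y]\sqsubseteq y'$.
    Finally, $A_i\in j(\calA)\cap y'$ and $y'\cap\lambda\in A_i$, so $y'$ catches
    $j(\calA)$. Hence $j(y)\notin j(B)$, contradicting the elementarity of $j$.
  \end{proof}

  We return to $V[G]$. Let $R\subseteq S$ be stationary. For club many
  $x\in[\lambda]^\omega$,
  \[
    F_\kappa[x]\cap\lambda=x,\qquad g[x]\cap\lambda=x,\qquad\text{and}\qquad
    \calA\in g[x].
  \]
  If such an $x$ is in $R$, then the requirement at $x$ gives
  $F_\kappa[x]\in Y(S,b_\kappa)$. By Claim \ref{claim:semiproper}, $g[x]$ then
  catches $\calA$, so there is $\xi\in x$ with $x\in g(\xi)\in\calA$. By normality,
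  one $\xi$ works for stationarily many $x\in R$, and $R\cap g(\xi)$ is stationary.
  Thus $\calA$ is predense in $V[G]$.
\end{proof}

\begin{remark}
  In this model, the sets $E\subseteq\lambda$ for which
  $\{x\in S\mid\sup(x)\in E\}$ is nonstationary form a countably complete,
  $\lambda^+$-saturated ideal on $\lambda$ itself that contains all bounded sets.
\end{remark}

If the ideal need not be a restriction of $\NS_{\omega_1,\lambda}$, then the L\'evy
collapse is enough. For $\lambda=\omega_1$ and supercompact $\delta$, this was shown
in \cite{FMS}.

\begin{corollary}\label{cor:Levy}
  Suppose that $\lambda$ is a regular uncountable cardinal and $\delta>\lambda$ is
  Woodin. Then $\Col(\lambda,{<}\delta)$ forces that there is a saturated ideal on
  $[\lambda]^\omega$.
\end{corollary}

\begin{proof}
  Let $\bb{P}$ be as in the proof of Theorem \ref{thm:main}. At successor
  coordinates $\sigma$, all requirements hold trivially. Restriction to these
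  coordinates is therefore a projection from $\bb{P}$ onto the
  ${<}\lambda$-support product of the posets ${}^{<\lambda}(\lambda+\sigma)$, which
  is forcing equivalent to $\Col(\lambda,{<}\delta)$. Work in an extension by this
  product, and let $\bb{R}$ be the quotient forcing. Then $\bb{R}$ has the
  $\delta$-cc and adds no countable sets of ordinals. Let
  \[
    I=\{A\subseteq[\lambda]^\omega\mid{}
    \Vdash_{\bb{R}}\text{``}A\cap\dot S\text{ is nonstationary''}\}.
  \]
  This is a proper, normal, fine ideal. Suppose that
  $\langle A_i\mid i<\delta\rangle$ is an antichain modulo $I$, and choose
  $r_i\in\bb{R}$ forcing that $A_i\cap\dot S$ is stationary. By the chain condition,
  some condition forces that $\delta$ many of the $r_i$ are in the generic filter.
  It thereby forces that $\NS_{\omega_1,\lambda}\rest\dot S$ is not saturated, a
  contradiction.
\end{proof}

We can also treat all regular cardinals at once. Matsubara and Shelah \cite{MS}
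proved that, if $\lambda$ is a singular strong limit cardinal, then no restriction
of $\NS_{\omega_1,\lambda}$ to a stationary set is precipitous. Saturated ideals are
precipitous, so under $\mathsf{GCH}$ local saturation is impossible at singular
cardinals.

\begin{corollary}\label{cor:global}
  Suppose that there is a proper class of Woodin cardinals. Then there is a class
  forcing extension in which
  \begin{enumerate}
    \item $\mathsf{ZFC}$ and $\mathsf{GCH}$ hold;
    \item for every uncountable cardinal $\lambda$, $\NS_{\omega_1,\lambda}$ is
    locally saturated if and only if $\lambda$ is regular.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Iterate with full supports along the ordinals. At stage $\alpha$, let
  $\lambda_\alpha$ be the least regular uncountable cardinal of the current model
  that is at least $\sup_{\beta<\alpha}\delta_\beta$. Let $\delta_\alpha$ be a Woodin
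  cardinal of $V$ above this supremum and above the size of the iteration so far.
  It is still Woodin, and we force as in Theorem \ref{thm:main} for $\lambda_\alpha$
  and $\delta_\alpha$.

  The rest of the iteration after stage $\alpha$ is $\delta_\alpha$-closed. Hence
  $\mathsf{ZFC}$ is preserved, and the regular uncountable cardinals of the final
  model are exactly the $\lambda_\alpha$. Each satisfies
  $\lambda_\alpha^{<\lambda_\alpha}=\lambda_\alpha$, which gives $\mathsf{GCH}$. A
  $\delta_\alpha$-closed forcing adds no subsets of $\lambda_\alpha$, so it does not
  change the quotient algebra produced at stage $\alpha$. Nor does it add an
  antichain of size $\delta_\alpha$ to this algebra, since a descending sequence of
  conditions deciding the members one by one would yield such an antichain before
  the forcing. So local saturation holds at every $\lambda_\alpha$. It fails at
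  singular cardinals by \cite{MS}.
\end{proof}

\section{Consistency strength}
\label{sec:Strength}

We now show that the Woodin cardinal in Theorem \ref{thm:main} is necessary. We
collapse $\lambda$ with the familiar poset of finite $\in$-chains, and compute the
resulting ideal by an instance of Foreman's duality argument
\cite{ForemanDuality}. We need the following standard fact.

\begin{fact}[{see \cite[\S 2]{ForemanHandbook}}]\label{fact:ultrapower}
  Suppose that $I$ is a saturated ideal on $[\lambda]^\omega$ and $U$ is generic for
  $\calP([\lambda]^\omega)/I$. Then the ultrapower $j:V\rightarrow M$ by $U$ is
  well-founded, the identity function represents $j[\lambda]$, and $M$ is closed
  under $\lambda$-sequences in $V[U]$. In particular, $\lambda$ is countable in $M$
  and $\omega_1^{V[U]}=(\lambda^+)^V$.
\end{fact}

\begin{theorem}\label{thm:lower}
  Suppose that $\lambda=\lambda^{\aleph_0}$ is a regular cardinal and there is a
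  saturated ideal on $[\lambda]^\omega$. Then there is a forcing extension in which
  $\omega_1$ carries a presaturated ideal.
\end{theorem}

\begin{proof}
  Let $I$ be the given ideal. Fix a transitive set $X\supseteq\lambda$ of size
  $\lambda$ with $[X]^\omega\subseteq X$. Let $\calC$ be the club of all
  $a\in[X]^\omega$ such that every countable element of $a$ is a subset of $a$. The
  relation $\in$ is transitive on $\calC$. Let $\bb{E}$ consist of the finite subsets
  of $\calC$ that are linearly ordered by $\in$, under reverse inclusion. For
  $a\in\calC$, let $\bb{E}_a=\{r\in\bb{E}\mid r\subseteq a\}$.

  If $a\in q\in\bb{E}$ and $q\cap a\subseteq r\in\bb{E}_a$, then
  $q\cup r\in\bb{E}$. So $\{a\}$ forces that the generic filter meets every dense
  subset of $\bb{E}_a$ from the ground model, and $\{a\}$ is compatible with all
  members of $\bb{E}_a$. It follows that $\bb{E}$ is proper. The generic chain covers
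  $X$ and its proper initial segments are countable, so $\bb{E}$ forces that
  $|\lambda|=\omega_1$. As $|\bb{E}|=\lambda$, it also forces that
  $\omega_2=(\lambda^+)^V$.

  Let $U$ and $j:V\rightarrow M$ be as in Fact \ref{fact:ultrapower}, and let
  $a^*=j[X]$. Then $a^*$ is a countable set in $M$, and $a^*\in j(\calC)$ because
  $j(c)=j[c]$ for countable $c$. Also, $j$ maps $\bb{E}$ isomorphically onto
  $j(\bb{E})_{a^*}$. Let $k$ be $j(\bb{E})$-generic over $V[U]$ with $\{a^*\}\in k$.
  Then $h=j^{-1}[k]$ is $\bb{E}$-generic over $V$, and $j$ lifts to
  $j^*:V[h]\rightarrow M[k]$. Since $M$ is closed under countable sequences in
  $V[U]$, the poset $j(\bb{E})$ is defined there from $j(X)$ just as $\bb{E}$ was
  defined from $X$. It is therefore proper in $V[U]$. So $\omega_2^{V[h]}$ is still a
  cardinal in $V[U][k]$.

  Let $\bb{D}$ be the Boolean completion of the two-step iteration that adds $U*k$.
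  In $V[h]$, let $\bb{R}$ be the quotient of $\bb{D}$ by the generic filter on the
  complete subalgebra generated by the name for $h$. For
  $E\subseteq[\lambda]^\omega$ in $V[h]$, let $\pi(E)\in\bb{R}$ be the Boolean value
  of the statement $j[\lambda]\in j^*(E)$. Then $\pi$ is a homomorphism, and its
  kernel $J$ is a normal, fine ideal.

  The range of $\pi$ is dense in $\bb{R}$. Indeed, the conditions of the form
  $(A,[f])$, where $A$ is $I$-positive and $f:A\rightarrow\bb{E}$ is in $V$, are
  dense in $\bb{D}$. For such a condition, let $E=\{z\in A\mid f(z)\in h\}$. Then
  \[
    j[\lambda]\in j^*(E)\quad\Longleftrightarrow\quad A\in U\text{ and }[f]_U\in k,
  \]
  so $\pi(E)$ is the image of $(A,[f])$ in $\bb{R}$.

  Forcing with $\calP([\lambda]^\omega)/J$ over $V[h]$ is thus equivalent to forcing
  with $\bb{R}$, and so it preserves $\omega_2$. The generic ultrapower embeds into
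  $M[k]$ by $[f]\mapsto j^*(f)(j[\lambda])$, so $J$ is precipitous. Finally, in
  $V[h]$, write $\lambda$ as the union of a continuous, strictly increasing chain
  $\langle z_\xi\mid\xi<\omega_1\rangle$ in $[\lambda]^\omega$. Its range is a club,
  and hence is in the dual filter of $J$. Pulling $J$ back along
  $\xi\mapsto z_\xi$ gives a presaturated ideal on $\omega_1$.
\end{proof}

\begin{corollary}
  The following are equiconsistent over $\mathsf{ZFC}$.
  \begin{enumerate}
    \item There is a Woodin cardinal.
    \item $\mathsf{CH}$ holds and $\NS_{\omega_1,\omega_2}$ is locally saturated.
    \item There is a saturated ideal on $[\lambda]^\omega$ for some regular
    $\lambda=\lambda^{\aleph_0}\geq\omega_2$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  From (1), force $\mathsf{CH}$ by a small forcing and then apply Theorem
  \ref{thm:main} with $\lambda=\omega_2$ to obtain (2). Clearly (2) implies (3). The
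  consistency of (3) gives that of (1) by Theorems \ref{thm:lower} and
  \ref{thm:JensenSteel}.
\end{proof}

\section{Questions}
\label{sec:Questions}

The generic embeddings obtained here have critical point $\omega_1$. In the proof
of Theorem \ref{thm:iteration}, countability is what allows us to build a generic
sequence over a model however that model was obtained. For models of size
$\aleph_1$ this normally requires some form of internal approachability, which
catching antichains need not preserve. So our method does not answer the following.

\begin{question}
  Is the existence of a normal $\omega_3$-saturated ideal on $\omega_2$ consistent
  relative to a Woodin cardinal, or to a supercompact cardinal?
\end{question}

The closure of our forcing depends on the fact that stationarily many ordinals of
countable cofinality are not suprema of members of $S$. In Theorem
\ref{thm:Shelah} there is no such restriction.

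\begin{question}
  Let $\lambda\geq\omega_2$ be regular. Can one force, from a Woodin cardinal, that
  $\NS_{\omega_1,\lambda}\rest S$ is saturated for some $S$ such that
  $\{x\in S\mid\sup(x)\in E\}$ is stationary whenever $E\subseteq\lambda$ is a
  stationary set of ordinals of countable cofinality?
\end{question}

\end{document}
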